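# Two cuts per agent: cake-cutting among families and with unequal entitlements

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cake is to be divided among families with arbitrary entitlements and $n$ members in total. We prove that $2n-1$ cuts suffice for every agent to value her family's piece at exactly its entitlement. For every number $k\ge2$ of families, this is within one cut of optimal. The previous bounds were $O(n\log k)$ for families and $3n-4$ for individuals. For equal entitlements, we show that satisfying a fraction $h\ge1/k$ of every family takes $2(h-1/k)n+O(k)$ cuts in the worst case, answering two questions of Segal-Halevi and Nitzan. We also prove the bound conjectured by Goldberg and Li for consensus division in a rational ratio. All these results follow from a sharp generalization of Alon's necklace-splitting theorem.

## 1. Introduction

The cake is $[0,1]$. Each of $n$ agents has a nonatomic Borel probability measure $V_i$ on it. The agents are partitioned into nonempty families $F_1,\dots,F_k$, with positive entitlements $t_1,\dots,t_k$ summing to $1$.

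An *allocation* is a step function $\chi:[0,1]\to\{1,\dots,k\}$. Family $j$ receives $X_j=\chi^{-1}(j)$. The number of jumps of $\chi$ is denoted $\operatorname{cuts}(\chi)$, so the pieces have $\operatorname{cuts}(\chi)+1$ components in total.

Agent $i\in F_j$ is *satisfied* if $V_i(X_j)\ge t_j$. An allocation is *$h$-democratic* if it satisfies at least a fraction $h$ of each family, and *unanimously proportional* if it satisfies everyone. We ask how many cuts these guarantees require.

### Previous results

**Families.** Segal-Halevi and Nitzan [12] introduced this model and proved that $(2n-2)\lceil\log_2k\rceil$ cuts suffice for unanimous proportionality. For equal entitlements, they showed that $h$-democratic allocations may need $n(hk-1)/(k-1)$ components. They asked whether this lower bound is attainable for $h=1$ and for $h=1/2$. For three families, their bounds on the number of components were $n$ and $2n-1$ when $h=1$, and $n/4$ and $n/2$ when $h=1/2$.

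**Individuals with unequal entitlements.** For $k=n$, Segal-Halevi [11] proved a lower bound of $2n-2$ cuts and an upper bound of $O(n\log n)$. He conjectured that $2n-2$ cuts suffice. Crew, Narayanan and Spirkl [3] obtained $3n-4$, the best previous bound (see also [10]).

**Consensus in a given ratio.** Stromquist and Woodall [13] showed that, for $n\ge2$, a set that all agents value at a prescribed $\alpha$ can be cut out with $2n-2$ cuts. For $\alpha=\ell/q$ in lowest terms, Goldberg and Li [7] proved a lower bound of $2n(q-1)/q-q$ and conjectured that its leading term is tight. They proved this for a subset of the rationals. For prime $q$, that subset contains only $\ell=1$ and $\ell=q-1$.

### New results

**Theorem 1 (arbitrary entitlements).** There is always an allocation with at most $2n-1$ cuts such that
$$V_i(X_j)=t_j\qquad\text{for all } j \text{ and all } i\in F_j.$$
If all entitlements are multiples of $1/q$, then $\lfloor 2n(q-1)/q\rfloor$ cuts suffice. For every $2\le k\le n$, some instance needs $2n-2$ cuts for unanimous proportionality.

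Thus the worst-case cost is independent of the number of families, up to one cut. For individuals, the theorem improves $3n-4$ to $2n-1$. It falls one cut short of Segal-Halevi's conjecture, which we do not settle.

For equal entitlements, let $C_h(n,k)$ be the least number of cuts that guarantees an $h$-democratic allocation for all valuations and all groupings of $n$ agents into $k$ families.

**Theorem 2 (equal entitlements).** For $2\le k\le n$ and $1/k\le h\le1$,
$$2\Big(h-\frac1k\Big)n-2k\;\le\; C_h(n,k)\;\le\;2\Big(h-\frac1k\Big)n+4(k-1).$$

Both questions above therefore have negative answers for every $k\ge3$. For three families, unanimity costs $4n/3+O(1)$ cuts and a weak majority costs $n/3+O(1)$. For $h\le1/k$, connected pieces were already known to suffice [12].

**Theorem 3 (the Goldberg–Li conjecture).** For any $n$ agents and any rational $\ell/q\in[0,1]$, at most $2n(q-1)/q$ cuts suffice to cut out a set that every agent values at exactly $\ell/q$.

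Theorems 1 and 3 are cases of a general principle. Throughout, a *vector measure* is a tuple of finite signed Borel measures on $[0,1]$ without point masses. A map $v$ from allocations to $\mathbb R^n$ is *additive* if
$$v(\chi)=\sum_j\lambda_j(\chi^{-1}(j))$$
for some $\mathbb R^n$-valued vector measures $\lambda_1,\dots,\lambda_k$. This allows goods, chores, and values for other families' pieces. Here $k$ is arbitrary.

**Theorem 4 (removing a lottery).** Let $v$ be additive with values in $\mathbb R^n$, $n\ge1$. Let $\chi$ be a finitely supported random allocation with $\mathbb E\operatorname{cuts}(\chi)=c$. Then some allocation $\eta$ satisfies
$$v(\eta)=\mathbb E\,v(\chi),\qquad \operatorname{cuts}(\eta)<c+2n.$$
If all probabilities are multiples of $1/q$, one can take $\operatorname{cuts}(\eta)\le c+2n(q-1)/q$.

This is a quantitative form of the convexity theorem of Lyapunov and of Dvoretzky, Wald and Wolfowitz [5], with no dependence on $k$.

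### The crossover theorem

Picture $q$ parallel copies of $[0,1]$, called *tracks*. Along them run $q$ *strands*, one per track. At any point, two strands may exchange tracks.

Formally, a *wiring* is a step function $\pi:[0,1]\to S_q$, where $\pi_x(s)$ is the track of strand $s$ at position $x$. Let $d(\sigma,\tau)$ be the least number of transpositions whose product is $\sigma^{-1}\tau$. This metric is invariant under left and right multiplication. The number of exchanges in $\pi$ is
$$\operatorname{cost}(\pi)=\sum_{0<x<1} d(\pi_{x-},\pi_{x+}).$$
If track $a$ carries a vector measure $\mu_a$, then strand $s$ collects the vector measure
$$\mu^\pi_s(A)=\sum_{a=1}^q\mu_a\big(\{x\in A:\pi_x(s)=a\}\big).$$

**Theorem 5 (crossover theorem).** For any $\mathbb R^n$-valued vector measures $\mu_1,\dots,\mu_q$, there is a wiring $\pi$ of cost at most $n(q-1)$ such that
$$\mu_s^\pi([0,1])=\frac1q\sum_{a=1}^q\mu_a([0,1])\qquad\text{for every } s.\tag{1}$$

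The case $\mu_2=\dots=\mu_q=0$ is Alon's necklace-splitting theorem [1]: thief $s$ receives $\{x:\pi_x(s)=1\}$. That case also shows that $n(q-1)$ is optimal. If the coordinates of $\mu_1$ are uniform on $n$ disjoint intervals, each interval must contain $q-1$ exchanges.

In our applications, the tracks are whole allocations. An exchange affects only two strands, so some strand takes part in at most $2n(q-1)/q$ exchanges. We keep that strand. The idea of keeping the least fragmented of several equally valuable outcomes comes from Stromquist and Woodall [13].

## 2. The space of wirings

We identify step functions that differ at finitely many points. For step functions with values in a fixed finite set, let $\delta(f,g)$ be the length of $\{x:f(x)\ne g(x)\}$. We use two elementary facts about this metric.

* The step functions with at most $N$ jumps form a compact space. Indeed, for each sequence of $N+1$ values, the jump positions range over the simplex $0\le x_1\le\dots\le x_N\le1$.
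* On this space, $f\mapsto\mu(f^{-1}(a))$ is continuous for every vector measure $\mu$. Indeed, $\{f\ne g\}$ consists of at most $2N+1$ intervals on each of which $f$ and $g$ are constant, and $x\mapsto\mu([0,x])$ is uniformly continuous.

Let $W_M$ be the space of wirings of cost at most $M$. It is compact by the same argument, using only sequences $\sigma_0,\dots,\sigma_M$ with $d(\sigma_{r-1},\sigma_r)\le1$. A permutation $\omega\in S_q$ acts on $W_M$ by relabelling strands: $(\pi\omega)_x=\pi_x\circ\omega$. Strand $s$ of $\pi\omega$ is strand $\omega(s)$ of $\pi$.

The key step is that one spare exchange suffices to untangle all wirings continuously.

**Lemma 6.** The inclusion $W_M\hookrightarrow W_{M+1}$ is null-homotopic.

*Proof.* Regard $S_r$ as the subgroup of $S_q$ fixing $r+1,\dots,q$. For $2\le r\le q$, define $\rho:S_r\to S_{r-1}$ by
$$\rho\sigma=(r\;\;\sigma(r))\circ\sigma,$$
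where $(r\;\;r)$ is the identity. Thus $\rho\sigma$ fixes $r$, sends $\sigma^{-1}(r)$ to $\sigma(r)$, and agrees with $\sigma$ elsewhere. We claim that
$$d(\sigma,\rho\sigma)\le1,\qquad d(\rho\sigma,\rho\tau)\le d(\sigma,\tau).\tag{2}$$

The first inequality is immediate. For the second, recall that $d(\sigma,\tau)$ is $q$ minus the number of cycles of $\sigma^{-1}\tau$. So a shortest path between elements of $S_r$ can be taken inside $S_r$, and it suffices to treat $\tau=\sigma\circ(a\;\;b)$ with $a,b\le r$. Put $c=\sigma^{-1}(r)$.

* If $c\in\{a,b\}$, then $\rho\sigma$ and $\rho\tau$ agree outside $\{a,b\}$.
* If $c,r\notin\{a,b\}$, then both send $c$ to $\sigma(r)=\tau(r)$, so they again agree outside $\{a,b\}$.
* If $c\notin\{a,b\}$ and, say, $b=r$, then they agree outside $\{a,c\}$.

Two permutations that differ in at most two places have distance at most $1$. This proves (2).

For $\pi\in W_M$ with values in $S_r$, and $u\in[0,1]$, set
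$$H_u(\pi)_x=\begin{cases}\rho\pi_x,&x<u,\\ \pi_x,&x\ge u.\end{cases}$$
By (2), jumps to the left of $u$ do not increase in cost, and the cost at $u$ increases by at most $1$. Jumps to the right are unchanged. Hence $H_u(\pi)\in W_{M+1}$. The homotopy is continuous, since
$$\delta(H_u(\pi),H_{u'}(\pi'))\le\delta(\pi,\pi')+|u-u'|.$$

It starts at $\pi$ and ends at $\rho\circ\pi$, which takes values in $S_{r-1}$ and *again has cost at most $M$*. We can therefore concatenate these homotopies for $r=q,q-1,\dots,2$ without leaving $W_{M+1}$. At the end, every wiring has become the constant identity wiring. ∎

Splitting off the transposition that fixes the largest point also appears in Visy's work on the word-length filtration of symmetric groups [14].

Let $p$ be prime, and let $E_M$ be the join of $M+1$ copies of the discrete space $\mathbb Z_p$, with the diagonal action. Our only topological input is the following standard theorem.

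**The $\mathbb Z_p$ Borsuk–Ulam theorem** [2, 4]. If $M\ge D(p-1)$, then every continuous map $E_M\to\mathbb R^D$ is constant on some $\mathbb Z_p$-orbit.

**Lemma 7.** Let $\omega\in S_q$ have prime order $p$, and let $f:W_{D(p-1)}\to\mathbb R^D$ be continuous. Then some $\pi\in W_{D(p-1)}$ satisfies
$$f(\pi)=f(\pi\omega)=\dots=f(\pi\omega^{p-1}).$$

*Proof.* Let $\mathbb Z_p$ act on wirings through $\omega$. We construct equivariant maps $\varphi_M:E_M\to W_M$ inductively. Let $\varphi_0$ send $b\in\mathbb Z_p$ to the constant wiring $\omega^b$.

The space $E_{M+1}=E_M*\mathbb Z_p$ consists of $p$ cones over $E_M$. They meet only in their common base, and the action permutes them cyclically. By Lemma 6, $\varphi_M$ extends over one cone as a map into $W_{M+1}$. Extend it to the other cones by equivariance. The extensions agree on the base because $\varphi_M$ is equivariant. This defines $\varphi_{M+1}$.

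Now apply the Borsuk–Ulam theorem to $f\circ\varphi_{D(p-1)}$. ∎

## 3. Proof of the crossover theorem

We prove a stronger statement, which is needed for Theorem 2.

In addition to $\mu_1,\dots,\mu_q$, suppose we are given disjoint finite sets $U_1,\dots,U_k$ of *voters*. Voter $i$ has a weight $w_i\ge0$ and, on each track $a$, a finite signed measure $\nu_{i,a}$ without point masses. She *approves* strand $s$ of $\pi$ if
$$\nu^\pi_{i,s}([0,1])\ge\frac1q\sum_a\nu_{i,a}([0,1]).$$
Write $w(U_j)=\sum_{i\in U_j}w_i$. We allow $n=0$ or $k=0$.

**Proposition 8.** There is a wiring of cost at most $(n+k)(q-1)$ that satisfies (1) and has the following property. For every strand $s$ and every $j$, the voters in $U_j$ who approve $s$ have total weight at least $w(U_j)/q$.

Theorem 5 is the case $k=0$. The reduction to primes below follows Alon [1]. Assigning voters fractionally to their favourite parts is an idea of Gale [6], used for necklaces in [9, 10].

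*Proof.* Put $D=n+k$. We use induction on $q$. The cases $D=0$ and $q=1$ are trivial.

Write $q=pm$ with $p$ prime. Partition the strands into blocks $B_0,\dots,B_{p-1}$ of size $m$. Choose $\omega\in S_q$ of order $p$ with $\omega(B_b)=B_{b+1}$, indices modulo $p$.

*Step 1: balance the blocks.* Define
$$\Phi_b(\pi)=\sum_{s\in B_b}\mu_s^\pi([0,1]),\qquad y_{i,b}(\pi)=\sum_{s\in B_b}\nu_{i,s}^\pi([0,1]).$$
At each position, every track carries exactly one strand. Hence
$$\sum_b\Phi_b(\pi)=\Phi:=\sum_a\mu_a([0,1]),\qquad \sum_b y_{i,b}(\pi)=y_i:=\sum_a\nu_{i,a}([0,1]).$$

For a positive integer $L$, put
$$\theta^L_{i,b}(\pi)=\frac{\exp(Ly_{i,b}(\pi))}{\sum_{b'}\exp(Ly_{i,b'}(\pi))},$$
and define continuous maps $f_b:W_{D(p-1)}\to\mathbb R^D$ by
$$f_b(\pi)=\Big(\Phi_b(\pi),\ \sum_{i\in U_1}w_i\theta^L_{i,b}(\pi),\ \dots,\ \sum_{i\in U_k}w_i\theta^L_{i,b}(\pi)\Big).$$
Then $f_0(\pi\omega^b)=f_b(\pi)$. By Lemma 7, all the $f_b$ agree at some $\pi^L\in W_{D(p-1)}$. Their sum is $(\Phi,w(U_1),\dots,w(U_k))$, so each equals $1/p$ times this vector.

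By compactness, along a subsequence $L\to\infty$ we have $\pi^L\to\pi\in W_{D(p-1)}$ and $\theta^L_{i,b}(\pi^L)\to\theta_{i,b}\in[0,1]$. In the limit,
$$\Phi_b(\pi)=\frac{\Phi}{p},\qquad \sum_{i\in U_j}w_i\theta_{i,b}=\frac{w(U_j)}p.\tag{3}$$
If $y_{i,b}(\pi)<y_{i,b'}(\pi)$ for some $b'$, then $\theta_{i,b}=0$. Consequently,
$$\theta_{i,b}>0\quad\Longrightarrow\quad y_{i,b}(\pi)\ge y_i/p.\tag{4}$$

*Step 2: balance within each block.* Regard the $m$ strands in $B_b$ as new tracks, carrying the measures $\mu_s^\pi$ and $\nu_{i,s}^\pi$. Give voter $i$ the new weight $w_i\theta_{i,b}$. The induction hypothesis gives a wiring $\tau^b$ of this block with cost at most $D(m-1)$.

Let $\tau_x\in S_q$ act as $\tau^b_x$ on each $B_b$, and consider the wiring $x\mapsto\pi_x\circ\tau_x$. Its strand $s$ follows strand $\tau_x(s)$ of $\pi$. By the invariance of $d$ and the triangle inequality, its cost is at most
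$$D(p-1)+pD(m-1)=D(q-1).$$

Each strand $s\in B_b$ collects $\Phi_b(\pi)/m=\Phi/q$, which proves (1).

By induction and (3), the voters of $U_j$ who approve $s$ within its block have new weight at least $w(U_j)/(pm)$. By (4), each of them with positive new weight values $s$ at least $y_{i,b}(\pi)/m\ge y_i/q$. She therefore approves $s$ in the original problem. Original weights are at least new weights, so the required bound follows. ∎

## 4. From wirings to allocations

Given allocations $\chi_1,\dots,\chi_q$ and a wiring $\pi$, define allocations
$$\eta_s(x)=\chi_{\pi_x(s)}(x),\qquad s=1,\dots,q.$$
At a point $x$, at most $2d(\pi_{x-},\pi_{x+})$ strands change tracks. Any other strand has a cut at $x$ only if the allocation on its track does, and distinct strands occupy distinct tracks. Summing over $x$ gives
$$\sum_s\operatorname{cuts}(\eta_s)\le\sum_a\operatorname{cuts}(\chi_a)+2\operatorname{cost}(\pi).\tag{5}$$

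**Proof of Theorem 4.** First suppose all probabilities are multiples of $1/q$. Then $\chi$ is uniform on a list $\chi_1,\dots,\chi_q$, with repetitions allowed. Put
$$\mu_a(A)=\sum_j\lambda_j\big(A\cap\chi_a^{-1}(j)\big).$$
Then $v(\chi_a)=\mu_a([0,1])$ and $v(\eta_s)=\mu_s^\pi([0,1])$. For the wiring given by Theorem 5, every $\eta_s$ has $v(\eta_s)=\mathbb E\,v(\chi)$. By (5), one of them has at most $c+2n(q-1)/q$ cuts.

For arbitrary probabilities, choose an outcome with the fewest cuts. Round the other probabilities down to multiples of $1/q$, and transfer the removed probability to the chosen outcome. This does not increase the expected number of cuts. The first part gives allocations $\eta^{(q)}$ with fewer than $c+2n$ cuts such that $v(\eta^{(q)})\to\mathbb E\,v(\chi)$ as $q\to\infty$.

All of them have at most $N=\lceil c\rceil+2n-1$ cuts. By compactness and continuity, a subsequential limit $\eta$ has at most $N<c+2n$ cuts and satisfies $v(\eta)=\mathbb E\,v(\chi)$. ∎

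**Proof of Theorem 1.** For $i\in F_j$, let $v_i(\chi)=V_i(X_j)$. This defines an additive map to $\mathbb R^n$. Consider the lottery that gives the whole cake to family $j$ with probability $t_j$. It has $c=0$, and $\mathbb E\,v_i=t_j$ for $i\in F_j$. Theorem 4 gives both upper bounds.

The lower bound is Segal-Halevi's example [11], with the agents grouped into families. Divide the cake into $2n-1$ equal intervals. Let $F_1$ be a single agent, uniform on the union of the $n$ odd-numbered intervals, with $1-1/n<t_1<1$. Let each other agent be uniform on her own even-numbered interval. Group these agents arbitrarily into $k-1$ families with positive entitlements.

If everyone is satisfied, then $X_1$ has positive length in every odd interval, and its complement has positive length in every even interval. This requires $2n-2$ cuts. ∎

**Proof of Theorem 3.** Use two pieces and put $v(\chi)=(V_i(X_1))_{i=1}^n$. Apply Theorem 4 to the lottery in which $X_1$ is the whole cake with probability $\ell/q$ and is empty otherwise. ∎

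**Remark.** The bound $2n-1$ alone needs only the Hobby–Rice halving theorem [8], which is the case $q=2$ of Theorem 5.

Take $2m$ allocations with $T$ cuts in total. Pair them, and lay the $m$ difference measures $\mu_a-\mu_{a'}$ end to end. With $n$ cuts, split this long interval into two sets of equal vector measure, and exchange the members of each pair on the second set. The $m$ first members now have the same total value as the $m$ second members. One of these two lists has at most $T/2+n$ cuts.

Start from $2^r$ constant allocations and repeat until one allocation remains. The average value is preserved, and $T$ stays below $2n$. Compactness then handles arbitrary entitlements. Lemma 6 is what gives the sharp constant for every denominator $q$.

## 5. Equal entitlements: proof of Theorem 2

**Upper bound.** Let $n_j=|F_j|$. In each family, select
$$e_j=\Big\lceil\frac{(kh-1)n_j}{k-1}\Big\rceil$$
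members. Since $1/k\le h\le1$, we have $0\le e_j\le n_j$. Put $e=\sum_je_j$. Let $U_j$ consist of the other members of $F_j$, each with weight $1$.

Take $q=k$ tracks, where track $a$ is the constant allocation $\chi_a\equiv a$. An agent $i\in F_j$ has measure $V_i$ on track $j$ and zero on the other tracks. Her value for strand $s$ is then her value for her family's piece in $\eta_s$. Her average value over the tracks is $1/k$.

Apply Proposition 8, using the $e$ selected agents as the coordinates of the vector measures and the $U_j$ as the sets of voters. The wiring has cost at most $(e+k)(k-1)$. In every $\eta_s$, the number of satisfied members of $F_j$ is at least
$$e_j+\frac{n_j-e_j}{k}=\frac{n_j+(k-1)e_j}{k}\ge hn_j.$$
So every $\eta_s$ is $h$-democratic. Since $e\le(kh-1)n/(k-1)+k$, inequality (5) shows that one of them has at most
$$\frac{2(e+k)(k-1)}k\le2\Big(h-\frac1k\Big)n+4(k-1)$$
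cuts.

**Lower bound.** Let $F_2,\dots,F_k$ be single agents with Lebesgue measure, and let $F_1$ have $m=n-k+1$ members. Its $i$-th member is uniform on
$$J_i=\Big[\frac{i-1}m,\ \frac{i-1}m+\varepsilon\Big].$$
Choose $0<\varepsilon<1/m$ so small that $\lfloor m/(k(1-m\varepsilon))\rfloor=\lfloor m/k\rfloor$.

An $h$-democratic allocation satisfies all the single agents, so $X_1$ has length at most $1/k$. Suppose $X_1$ has $r$ components, the $a$-th of which meets $s_a$ of the intervals $J_i$ in positive length. Then $S=\sum_as_a\ge hm$.

The $a$-th component contains at least $s_a-1$ of the gaps between consecutive $J_i$. Hence
$$(S-r)\Big(\frac1m-\varepsilon\Big)\le\frac1k.$$
As $S-r$ is an integer, the choice of $\varepsilon$ gives $S-r\le m/k$. Thus $r\ge(h-1/k)m$, and the number of cuts is at least
$$2r-2\ge2\Big(h-\frac1k\Big)(n-k+1)-2\ge2\Big(h-\frac1k\Big)n-2k.\qquad∎$$

## 6. Envy-freeness

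For envy-freeness, no constant number of cuts per agent suffices. An allocation is *unanimously envy-free* if $V_i(X_j)\ge V_i(X_{j'})$ for all $j,j'$ and all $i\in F_j$. Segal-Halevi and Nitzan [12] placed the worst-case number of cuts between $n-1$ and $(k-1)(n-1)$. A variant of their construction shows that the upper bound has the correct leading term for every fixed $k$.

**Proposition 9.** Unanimous envy-freeness can require $(k-1)(n-k+1)$ cuts.

*Proof.* Let $m=n-k+1$. Let the members of $F_1$ be uniform on the $m$ intervals $[(i-1)/m,i/m]$, respectively. Let the other families be single agents with Lebesgue measure.

Envy-freeness gives each agent value at least $1/k$. The measures in $F_1$ average to Lebesgue measure, so every piece has length at least $1/k$, and hence exactly $1/k$. It follows that $V_i(X_1)=1/k$ for each $i\in F_1$. Since $i$ envies nobody, she values all $k$ pieces at $1/k$. Each of the $m$ intervals therefore contains at least $k-1$ cuts in its interior. ∎
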